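\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Doubling Conjecture}
\newtheorem*{thmM2}{Theorem \ref{thm:M2}}
\newtheorem*{thmM3}{Theorem \ref{thm:M3}}
\newtheorem*{thmM4}{Theorem \ref{thm:M4}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}

\begin{document}

\title[The doubling conjecture]{Mean convex domains and the doubling
conjecture for positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2022, Rosenberg and Weinberger conjectured that a compact manifold
has a metric of positive scalar curvature with mean convex boundary as
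soon as its double has any metric of positive scalar curvature. This has
been verified under various assumptions on the fundamental groups. In
this article we prove the conjecture in every dimension $n\geq5$, with no
further hypothesis, and we disprove it in dimension four. We spend scalar curvature to
control the mean curvature of a family of hypersurfaces, first by
dilating them and then, as in the parabolic constructions of Bartnik and
Lin, by letting the lapse blow up. Carried out in a
covering space of the double, this gives a symmetric metric on the double
of a larger manifold, from which the original one is recovered by
surgery. No regularity theory for minimal hypersurfaces is needed when
$n\geq5$.
\end{abstract}

\maketitle

%%%% Introduction

\section{Introduction}
\label{intro}

A time symmetric initial data set for Einstein's equations is a
Riemannian manifold, and its scalar curvature $R$ measures the energy
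density. If two such manifolds are joined along isometric boundaries with
outward mean curvatures $H_{1}$ and $H_{2}$, the seam contributes the term
\[
2\left(H_{1}+H_{2}\right)\delta_{\mathrm{seam}}
\]
to $R$. The simplest case is the double
\[
dM=M\cup_{\partial M}M
\]
of a compact manifold $M$. We call $\partial M$ mean convex if $H>0$,
where $H$ is the divergence of the outward unit normal. Gromov and Lawson
\cite{GL80a} showed that if $M$ has positive scalar curvature and mean
convex boundary, then the seam can be smoothed so that $dM$ has positive
scalar curvature; see also \cite{Alm85,BH23}. Rosenberg and Weinberger
\cite{RW23} proposed the converse.

\begin{conj}
If $dM$ admits a metric of positive scalar curvature, then $M$ admits a
metric of positive scalar curvature with mean convex boundary.
\end{conj}

The given metric on $dM$ need not respect the reflection, and $\partial M$
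is null-homologous in $dM$, so there is no evident hypersurface along
which to cut. Dimensions two and three are governed by the Gauss--Bonnet
formula and by the classification of Carlotto and Li \cite{CL24}, and we do
not discuss them. Rosenberg and Weinberger verified several special cases
in higher dimensions. The closest earlier work is that of Frenck
\cite{Fre26}. He proved the conjecture when the inclusion of the boundary
satisfies a splitting condition on fundamental groups, by combining
surgery for scalar and mean curvature with area-minimizing hypersurfaces.
To our knowledge the general case has remained open.

A related technique is the parabolic method of Bartnik \cite{Bar93}, as
developed by Shi and Tam \cite{ST02} and by Smith and Weinstein
\cite{SW04}. One chooses the leaves of a foliation first, and then adjusts
the lapse $u$ in
\[
\bar{g}=u^{2}dt^{2}+g_{t}
\]
to obtain the desired scalar curvature. The equation for $u$ is parabolic
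when the leaves are mean convex. Lin \cite{Lin14} took
\[
g_{t}=t^{2}g(t),
\]
where $g(t)$ is a modified Ricci flow with fixed area form. Two features
of that construction have analogues here. The mean convexity of the leaves comes
entirely from the dilation $t^{2}$, whatever their shape. And a solution
with $u^{-1}=0$ on the first leaf makes that leaf totally geodesic.

Our proof has three steps. First, we pass to the covering space
$X$ of $dM$ that has the same fundamental group as $M$, and we dilate the
level sets of a smoothed distance function on $X$. A slow exponential
dilation costs little scalar curvature, but it makes distant hypersurfaces
so large that $M$ is enclosed by a compact mean convex domain $\Omega$
(Theorem \ref{thm:M3}). Second, we let the lapse blow up at
$\partial\Omega$, which gives a reflection invariant metric on $d\Omega$.
Last, we recover $dM$ from $d\Omega$ by equivariant surgery (Theorem
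\ref{thm:M2}). This is possible because each component of
$\Omega\setminus M$ contributes no more to the fundamental group of $X$
than the component of $\partial M$ to which it is attached. That
observation replaces the splitting condition.

Several ingredients are due to others. Exhausting an open manifold by
solutions of a prescribed mean curvature problem is Gromov's method of
$\mu$-bubbles \cite{Gro23}; compare \cite{CRZ23,CMM24}. The idea that a
singular mean convex boundary can be smoothed through its inner parallel
hypersurfaces is also Gromov's \cite{Gro14}. We prove the version we need
with the convolution of Greene and Wu \cite{GW79}; compare \cite{Wu87}. The
invariance of mean convexity under handles of codimension at least two
goes back to Lawson and Michelsohn \cite{LM84}, and it is used for the
present problem in \cite{Fre26}. In dimension four we play stable
classification against Seiberg--Witten theory, in the spirit of
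\cite{HKW03}.

All manifolds are smooth. They need not be orientable, and their
boundaries need not be connected. We prove four theorems.

\begin{thm}\label{thm:M1}
Let $M$ be a compact manifold with boundary, of dimension $n\geq5$. The
following are equivalent.
\begin{enumerate}
\item[(a)] $dM$ admits a metric of positive scalar curvature.
\item[(b)] $dM$ admits a metric of positive scalar curvature that is
invariant under the reflection.
\item[(c)] $M$ admits a metric of positive scalar curvature with mean
convex boundary.
\end{enumerate}
\end{thm}

This is a special case of a statement about domains in an arbitrary closed
manifold. A tilde denotes the universal cover.

\begin{thm}\label{thm:M2}
Let $Z$ be a closed connected manifold of dimension $n\geq5$ that admits a
metric of positive scalar curvature. Let $M\subset Z$ be a compact
connected domain with smooth boundary such that
$\pi_{1}(M)\rightarrow\pi_{1}(Z)$ is injective. Assume that $\tilde{Z}$ is
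spin or that $\tilde{M}$ is not spin. Then $M$ admits a metric of positive
scalar curvature with mean convex boundary.
\end{thm}

The analytic input holds in all dimensions $n\geq3$.

\begin{thm}\label{thm:M3}
Let $(X,g)$ be a connected Riemannian covering of a closed manifold of
dimension $n\geq3$ with positive scalar curvature. There is a metric
$\hat{g}$ on $X$, conformal to $g$ and of positive scalar curvature, such
that every compact subset of $X$ lies in the interior of a compact domain
whose boundary is smooth and mean convex for $\hat{g}$.
\end{thm}

The assumption $n\geq5$ in Theorem \ref{thm:M1} cannot be weakened to
$n\geq4$.

\begin{thm}\label{thm:M4}
There is a compact simply connected $4$-manifold $M$ with two boundary
components such that $dM$ admits a metric of positive scalar curvature,
while $M$ admits no metric of positive scalar curvature with mean convex
boundary.
\end{thm}

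Four sections follow. Section 2 records the equation for the lapse and
uses it to show that (b) and (c) are equivalent. Section 3 constructs mean
convex domains and proves Theorem \ref{thm:M3}. Section 4 contains the
surgery arguments and the proofs of Theorems \ref{thm:M2} and
\ref{thm:M1}. Section 5 treats dimension four.

%%%% Section 2

\section{Curvature calculations}
\label{sec:curv}

Let $g_{t}$ be a family of metrics on a closed manifold $N$, with scalar
curvatures $R_{t}$ and Laplacians $\Delta_{t}$. Put
\[
g=dt^{2}+g_{t},\qquad A_{0}=\frac{1}{2}\partial_{t}g_{t},\qquad
H_{0}=\tr_{g_{t}}A_{0},
\]
and let $R$ be the scalar curvature of $g$. In the metric
$\bar{g}=u^{2}dt^{2}+g_{t}$ the leaves have second fundamental form
$A=A_{0}/u$ and mean curvature $H=H_{0}/u$. By the Gauss equation and the
variation formula for $H$, the scalar curvature of $\bar{g}$ is
\[
\bar{R}=R_{t}-\frac{2}{u}\partial_{t}H-\frac{2}{u}\Delta_{t}u-H^{2}-|A|^{2}.
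\]
The case $u=1$ gives $R_{t}-R=2\partial_{t}H_{0}+H_{0}^{2}+|A_{0}|^{2}$.
Substituting this, we obtain the parabolic equation
\[
2H_{0}\frac{\partial u}{\partial t}
=2u^{2}\Delta_{t}u+\left(R_{t}-R\right)u-\left(R_{t}-\bar{R}\right)u^{3}.
\]
If $w=u^{-2}$ depends on $t$ only, it becomes
\begin{equation}\label{eq:w}
\bar{R}=wR+(1-w)R_{t}-H_{0}w'.
\end{equation}

To dilate the leaves and the lapse together, we use
$\hat{g}=e^{2\phi}g$. In dimension $n$ the scalar curvature, and the mean
curvature of a hypersurface with unit normal $\nu$, change by
\begin{equation}\label{eq:conf}
\begin{split}
\hat{R}&=e^{-2\phi}\left(R-2(n-1)\Delta\phi-(n-1)(n-2)|\nabla\phi|^{2}\right),\\
\hat{H}&=e^{-\phi}\left(H+(n-1)\partial_{\nu}\phi\right).
\end{split}
\end{equation}

We say that a compact manifold $Q$ has a \emph{positive symmetric double}
if $dQ$ admits a reflection invariant metric of positive scalar curvature.
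The next statement is known \cite{GL80a,Alm85,BH23}. Our proof uses the
condition $u^{-1}=0$ of \cite{Lin14}.

\begin{prop}\label{prop:lapse}
A compact manifold $Q$ of dimension $n\geq3$ has a positive symmetric
double if and only if it admits a metric of positive scalar curvature with
mean convex boundary.
\end{prop}

\begin{proof}
An invariant metric on $dQ$ makes $\partial Q$ totally geodesic. Choose
$\phi$ on $Q$ that is small in $C^{2}$ and has positive outward normal
derivative. By (\ref{eq:conf}), we then have $\hat{R}>0$ and $\hat{H}>0$.

Conversely, let $g$ have $R>0$ and mean convex boundary. Write
$g=dt^{2}+g_{t}$ on a collar $[-a,0]\times\partial Q$, with $t=0$ on the
boundary. For small $a$ there are constants $c,C>0$ such that
$H_{0}\geq c$ and $R_{t}\geq-C$ on the collar. Choose
$\Lambda>Ca^{2}/c$, and define
\[
y(t)=\exp\left(\frac{\Lambda}{a}-\frac{\Lambda}{t+a}\right),\qquad w=1-y.
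\]
The function $y$ vanishes to infinite order at $t=-a$, so
$\bar{g}=w^{-1}dt^{2}+g_{t}$ extends by $g$ to a smooth metric on the
interior of $Q$. Since $y'\geq\Lambda y/a^{2}$, equation (\ref{eq:w})
gives
\[
\bar{R}\geq(1-y)R+y\left(\frac{c\Lambda}{a^{2}}-C\right),
\]
which is bounded below by a positive constant.

We have $w(0)=0$ and $w'(0)<0$. Let $t(\tau)$ solve
\[
t''=\frac{1}{2}w'(t),\qquad t(0)=t'(0)=0.
\]
This solution is smooth and even, it is negative for small $\tau\neq0$,
and it satisfies $(t')^{2}=w(t)$. Hence
$\bar{g}=d\tau^{2}+g_{t(\tau)}$ near the boundary. Using $\tau$ as the
collar coordinate, we see that the double of $\bar{g}$ is a smooth
invariant metric of positive scalar curvature.
\end{proof}

%%%% Section 3

\section{Existence}
\label{sec:exist}

In this section we prove Theorem \ref{thm:M3}. We first find a bounded
open set that is mean convex in a weak sense (Lemma \ref{lem:bubble}). We
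then estimate the distance to its complement (Lemma \ref{lem:dist}), and
smooth a level set of that distance. If $X$ is compact, the domain $X$
itself will do, so we assume that $X$ is noncompact.

Fix a smooth radial function $\kappa\geq0$ on $\mathbb{R}^{n}$ with
support in the unit ball and with integral one. For a continuous function
$F$ on a Riemannian manifold, put
\begin{equation}\label{eq:conv}
F_{\delta}(x)=\int_{T_{x}X}F\left(\exp_{x}(\delta v)\right)\kappa(v)\,dv.
\end{equation}
This function is smooth wherever $\delta$ is less than the injectivity
radius \cite{GW79}.

Since $(X,g)$ covers a closed manifold, it has bounded geometry. Applying
(\ref{eq:conv}) with a fixed small $\delta$ to the distance from a point,
we get a smooth proper function $\rho\geq0$ with
\[
|\nabla\rho|+|\nabla^{2}\rho|\leq C_{0}.
\]
The scalar curvature of $g$ has a positive lower bound. By
(\ref{eq:conf}) we may therefore fix $\epsilon>0$ so small that
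\[
\hat{g}=e^{2\epsilon\rho}g
\]
has positive scalar curvature. This metric is complete. Let
$K_{0}\subset X$ be compact, and let $K$ be a compact smooth domain with
$K_{0}\subset\Int K$.

\begin{lem}\label{lem:bubble}
There are a bounded open set $E\supset\Int K$ and a constant $h_{0}>0$
with the following property. Let $p\in\partial E$, and let $\psi$ be a
smooth function near $p$ with $\psi(p)=0$, $d\psi(p)\neq0$ and
$\{\psi<0\}\subset E$. Then the $\hat{g}$-mean curvature of $\{\psi=0\}$
at $p$, in the direction of increasing $\psi$, is at least $h_{0}$.
\end{lem}

\begin{proof}
Let $P$ and $\hat{P}$ denote perimeter for $g$ and $\hat{g}$. Thus
$\hat{P}$ is the $g$-perimeter with weight $e^{\beta\rho}$, where
$\beta=(n-1)\epsilon$. Volumes and balls refer to $g$ unless we say
otherwise. Let $L$ be a large number with $K\subset\{\rho\leq L\}$, to be
fixed below, and put
\[
\sigma=\left(1+\vol\{\rho\leq L+1\}\right)^{-1}.
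\]
Choose a smooth function $f:X\rightarrow[-\sigma,1]$ with $f=-\sigma$ on
$\{\rho\leq L\}$ and $f=1$ on $\{\rho\geq L+1\}$. For sets $G\supset K$ of
finite volume, define
\[
J(G)=\hat{P}(G)+\int_{G}f\,dV_{g}.
\]
Then
\[
J(G)\geq\hat{P}(G)-1+\vol\left(G\cap\{\rho\geq L+1\}\right).
\]
So a minimizing sequence has bounded perimeter and volume. By local $BV$
compactness, lower semicontinuity of perimeter and Fatou's lemma, a
minimizer $G$ exists. Since $J(K)\leq\hat{P}(K)$, it satisfies
\begin{equation}\label{eq:energy}
\hat{P}(G)\leq\hat{P}(K)+1.
\end{equation}

Let $\partial G$ be the support of the perimeter measure, and let
$x\in\partial G$ with $\dist(x,K)>1$. Suppose that $G'$ differs from $G$ in
a compact subset of $B_{r}(x)$, where $r\leq1$. We have $|f|\leq1$, the
weight is at least one, and it varies by a factor of at most
$e^{2\beta C_{0}}$ on this ball. Minimality therefore gives
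\[
P(G;B_{r}(x))\leq e^{2\beta C_{0}}P(G';B_{r}(x))+\vol(G\triangle G').
\]
We now apply the usual density argument, as in the proof of
\cite[Theorem 21.11]{Mag12}. Comparison with $G\setminus B_{s}(x)$ and
$G\cup B_{s}(x)$, together with the isoperimetric inequality, shows that
$G$ and its complement each fill a definite fraction of a ball of definite
radius about $x$. The relative isoperimetric inequality then gives
\[
P(G;B_{1}(x))\geq c>0.
\]
The constant $c$ depends only on $\beta$, $C_{0}$ and the bounded geometry
of $g$, and not on $x$ or $L$. By (\ref{eq:energy}),
\[
c\,e^{\beta(\rho(x)-C_{0})}\leq\hat{P}(K)+1.
\]
Hence $\partial G\subset\{\rho\leq L_{0}\}$ for a constant $L_{0}$
independent of $L$. We fix $L>L_{0}$.

Let $E$ be the set of points having a neighborhood that is contained in
$G$ up to a null set. Then $E$ is open, $\Int K\subset E$, the set
$E\setminus G$ is null, and $\partial E\subset\partial G$. If $E$ were
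unbounded, it would contain infinitely many disjoint unit balls, because
$\partial E$ is compact. This is impossible since $G$ has finite volume.

Put $h_{0}=\sigma e^{-n\epsilon L}$, so that
$-f\,dV_{g}\geq h_{0}\,dV_{\hat{g}}$ on $\{\rho\leq L\}$. Suppose that the
asserted property fails for some $p$ and $\psi$. Replacing $\psi$ by
$\psi+\dist(\cdot,p)^{4}$, we may assume that
$\{\psi\leq0\}\setminus\{p\}\subset E$ near $p$. Let $\nu$ be the
$\hat{g}$-unit vector field in the direction of the gradient of $\psi$.
Choose a small ball $B\subset\{\rho<L\}$ about $p$ with
$\Div_{\hat{g}}\nu<h_{0}$ on $\bar{B}$.

The function $\psi$ is positive on the compact set
$\partial B\setminus E$. So for small $s>0$ the set $U=B\cap\{\psi<s\}$ is
such that $U\setminus G$ lies in a compact subset of $B$, up to a null
set. Moreover $U\setminus G$ has positive volume, because $p\notin E$. For
almost every such $s$, the divergence theorem on $U\setminus G$ gives
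\[
\hat{P}(G\cup U)-\hat{P}(G)
\leq\int_{U\setminus G}\Div_{\hat{g}}\nu\,dV_{\hat{g}}
<h_{0}\vol_{\hat{g}}(U\setminus G).
\]
Thus $J(G\cup U)<J(G)$, a contradiction.
\end{proof}

For the rest of the section, all geometric quantities refer to $\hat{g}$.
Let
\[
d(x)=\dist(x,X\setminus E).
\]
Choose $C_{R}\geq0$ with $\mathrm{Ric}\geq-C_{R}$ on $\bar{E}$. Then fix
$t_{0}>0$ such that $5t_{0}$ is less than the injectivity radius at every
point of $\bar{E}$, and
\[
K_{0}\subset\{d>4t_{0}\},\qquad4t_{0}C_{R}\leq h_{0}/2.
\]
Put $\mathcal{A}=\{t_{0}<d<4t_{0}\}$. Near each point of $\mathcal{A}$,
the function $d$ is an infimum of functions $d_{p}=\dist(\cdot,p)$,
$p\in\partial E$, with uniformly bounded Hessians. So $d$ is locally
semiconcave on $\mathcal{A}$. By Alexandrov's theorem it has a second
order Taylor expansion almost everywhere, and $\nabla^{2}d$ will denote
the resulting pointwise Hessian.

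\begin{lem}\label{lem:dist}
There is a constant $C_{1}\geq0$ such that, almost everywhere on
$\mathcal{A}$,
\[
|\nabla d|=1,\qquad\nabla^{2}d(\nabla d,\cdot)=0,\qquad
\nabla^{2}d\leq C_{1}\hat{g},\qquad\Delta d\leq-h_{0}/2.
\]
\end{lem}

\begin{proof}
Suppose that $d$ has a second order expansion at $x\in\mathcal{A}$. Put
$t=d(x)$, and let $p\in\partial E$ be a nearest point to $x$. Then
$d\leq d_{p}$, with equality at $x$. So $\nu=-\nabla d(x)$ is the initial
velocity of the unit speed geodesic from $x$ to $p$, and
\[
\nabla^{2}d_{p}-\nabla^{2}d\geq0\quad\mbox{at }x.
\]
Both functions are affine along this geodesic, so the nonnegative form
above vanishes on $(\nu,\nu)$. Therefore $\nu$ lies in its kernel. Since
$\nu$ also lies in the kernel of $\nabla^{2}d_{p}$, the first three
assertions follow.

Given $\eta>0$, choose a smooth function $\varphi$ with the same value and
gradient as $d$ at $x$, and with
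$\nabla^{2}\varphi(x)=\nabla^{2}d(x)-\eta\hat{g}$. Then $\varphi\leq d$
near $x$. Let $S$ be a small piece of $\{\varphi=t\}$ around $x$, oriented
by $\nu$. Its second fundamental form at $x$ is the restriction of
$-\nabla^{2}\varphi$. This is strictly larger than the restriction of
$-\nabla^{2}d_{p}$, which is the second fundamental form of the sphere
$\partial B_{t}(p)$ for the normal pointing towards $p$.

Consider vector fields along the geodesic from $x$ to $p$ that are normal
to it and vanish at $p$. On these fields the index form of the sphere is
nonnegative, and its null vectors are Jacobi fields that do not vanish at
$x$. The index form of $S$ is therefore positive definite. So $S$ has no
focal point on the geodesic, up to and including $p$.

After shrinking $S$, its parallel hypersurfaces $S_{s}$ are thus smooth
for $0\leq s\leq t$, and $p\in S_{t}$. A point near $p$ on the inner side
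of $S_{t}$ lies at distance less than $t$ from a point of $S$. Since
$d\geq t$ on $S$, such a point belongs to $E$. By Lemma \ref{lem:bubble},
the mean curvature of $S_{t}$ at $p$ is at least $h_{0}$. Along the
geodesic, the mean curvature of $S_{s}$ satisfies
\[
\frac{dH}{ds}=-|A|^{2}-\mathrm{Ric}(\partial_{s},\partial_{s})\leq C_{R}.
\]
Consequently
\[
-\Delta d(x)+(n-1)\eta=H_{S}(x)\geq h_{0}-4t_{0}C_{R}\geq h_{0}/2.
\]
Letting $\eta\rightarrow0$ proves the last assertion.
\end{proof}

\begin{thmM3}
Let $(X,g)$ be a connected Riemannian covering of a closed manifold of
dimension $n\geq3$ with positive scalar curvature. There is a metric
$\hat{g}$ on $X$, conformal to $g$ and of positive scalar curvature, such
that every compact subset of $X$ lies in the interior of a compact domain
whose boundary is smooth and mean convex for $\hat{g}$.
\end{thmM3}

\begin{proof}
We keep the notation above. Put $\lambda=(n-2)C_{1}+h_{0}/2$ and
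$F=e^{-\lambda d}$. This function is Lipschitz and locally semiconvex on
$\mathcal{A}$, and almost everywhere
\[
\nabla^{2}F=\lambda e^{-\lambda d}
\left(-\nabla^{2}d+\lambda\,\nabla d\otimes\nabla d\right).
\]
By Lemma \ref{lem:dist}, the form in parentheses has eigenvalues
$\lambda,\mu_{1},\dots,\mu_{n-1}$, where $\mu_{i}\geq-C_{1}$ and
$\sum\mu_{i}\geq h_{0}/2$. Any $n-1$ of these eigenvalues have sum at
least $h_{0}/2$. Hence there are constants $c_{0},C_{2}>0$ such that, at
almost every point of $\mathcal{A}$,
\begin{equation}\label{eq:convex}
\nabla^{2}F\geq-C_{2}\hat{g},\qquad
\tr_{\Pi}\nabla^{2}F\geq c_{0}\quad\mbox{for every hyperplane }\Pi.
\end{equation}

We claim that for small $\delta$ the convolution (\ref{eq:conv}) satisfies
\begin{equation}\label{eq:convex2}
\tr_{\Pi}\nabla^{2}F_{\delta}\geq c_{0}/2
\end{equation}
for every hyperplane $\Pi$ at every point of $\{2t_{0}\leq d\leq3t_{0}\}$.
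Cover this compact set by finitely many relatively compact charts in
$\mathcal{A}$, each with an orthonormal frame $e_{i}$. In such a chart,
$F_{\delta}$ is an average of functions $F\circ\Phi$, where
\[
\Phi(x)=\exp_{x}\left(\delta\sum v^{i}e_{i}(x)\right),\qquad|v|\leq1.
\]
These maps are diffeomorphisms onto their images, and they are
$O(\delta)$-close to the identity in $C^{2}$. Thus $F\circ\Phi$ is locally
semiconvex. Since $F$ is Lipschitz, we have almost everywhere
\[
\nabla^{2}(F\circ\Phi)=\Phi^{*}\nabla^{2}F+O(\delta).
\]
The form $T=\nabla^{2}F+C_{2}\hat{g}$ is nonnegative, so
(\ref{eq:convex}) gives
\[
\tr_{\Pi}\Phi^{*}T\geq(1-O(\delta))\tr_{d\Phi(\Pi)}T
\geq(1-O(\delta))\left(c_{0}+(n-1)C_{2}\right).
\]
It follows that $\tr_{\Pi}\nabla^{2}(F\circ\Phi)\geq c_{0}-O(\delta)$
almost everywhere. The distributional Hessian of a semiconvex function
dominates its pointwise Hessian. So the same inequality holds in the sense
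of distributions for every smooth field of hyperplanes $\Pi$. Averaging
over $v$ proves (\ref{eq:convex2}), since $F_{\delta}$ is smooth.

As $\delta\rightarrow0$, the functions $F_{\delta}$ converge uniformly to
$F$. By Sard's theorem we can choose a small $\delta$ and a regular value
$b$ of $F_{\delta}$ such that $F_{\delta}<b$ on $\{d=3t_{0}\}$ and
$F_{\delta}>b$ on $\{d=2t_{0}\}$. Then
\[
\Omega=\{d\geq3t_{0}\}\cup\{2t_{0}\leq d\leq3t_{0},\ F_{\delta}\leq b\}
\]
is a compact smooth domain with $K_{0}$ in its interior. By
(\ref{eq:convex2}), its boundary has mean curvature
\[
H=\frac{\tr_{T\partial\Omega}\nabla^{2}F_{\delta}}{|\nabla F_{\delta}|}>0.
\qedhere
\]
\end{proof}

%%%% Section 4

\section{Under surgery}
\label{sec:surgery}

We use three published results.

\begin{enumerate}
\item[(S1)] \emph{Equivariant surgery} \cite{BB83,Han08}. Let a finite
group act on a closed manifold with an invariant metric of positive scalar
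curvature. Any manifold obtained from it by equivariant surgery of
codimension at least three has an invariant metric of positive scalar
curvature.

\item[(S2)] \emph{Elimination of handles} \cite{Wal71}. Let $V$ be a
compact connected $m$-dimensional cobordism from $V_{0}$ to $V_{1}$, which
is a product along $\partial V_{0}$. We allow $V_{1}$ to be empty. If
$(V,V_{0})$ is $r$-connected and $r\leq m-4$, then $V$ is built on $V_{0}$
from handles of index greater than $r$. Dually, it is built on $V_{1}$
from handles of index at most $m-r-1$.

\item[(S3)] \emph{Surgery on circles} \cite[Chapter 1]{Wal99}. Say that a
manifold $Q$ lies \emph{over} a manifold $X$ if we are given a map
$q:Q\rightarrow X$ and a stable isomorphism between $TQ$ and $q^{*}TX$. If
$\dim Q\geq5$, then an embedded circle in the interior of $Q$ that is
null-homotopic in $X$ can be framed so that the trace of the surgery lies
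over $X$. The surgery divides $\pi_{1}(Q)$ by the normal closure of the
circle.
\end{enumerate}

\begin{lem}\label{lem:surgery}
Let $Q$ be a compact $n$-manifold with a positive symmetric double, where
$n\geq3$. Let $Q'$ be obtained from $Q$ by attaching a handle of index
$k\leq n-2$, or by an interior surgery of codimension at least three. Then
$Q'$ has a positive symmetric double.
\end{lem}

\begin{proof}
An interior surgery on $Q$ corresponds to a pair of surgeries on $dQ$ that
are exchanged by the reflection, so (S1) applies. A handle of index zero
adds a round sphere to $dQ$.

Now attach a handle of index $k\geq1$ along
$S^{k-1}\times D^{n-k}\subset\partial Q$. In $dQ$ the attaching sphere has
an invariant neighborhood $S^{k-1}\times D^{n-k+1}$, on which the
reflection changes the sign of the last coordinate. The double $dQ'$ is
obtained by replacing this neighborhood with $D^{k}\times S^{n-k}$. This
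is an equivariant surgery of codimension $n-k+1\geq3$, and (S1) applies
again.
\end{proof}

The next lemma is the reason for passing to a covering space.

\begin{lem}\label{lem:cover}
Let $M$ be a compact connected smooth domain in a connected manifold $X$,
and suppose that $\pi_{1}(M)\rightarrow\pi_{1}(X)$ is an isomorphism. Let
$W$ be a connected submanifold of $X\setminus\Int M$ that contains a
component $N$ of $\partial M$. Then $W$ meets no other component of
$\partial M$, and $\pi_{1}(W)$ and $\pi_{1}(N)$ have the same image in
$\pi_{1}(X)$.
\end{lem}

\begin{proof}
The preimage $\tilde{M}$ of $M$ in $\tilde{X}$ is connected. Suppose that
a path in $\tilde{X}\setminus\Int\tilde{M}$ joins two different components
of $\partial\tilde{M}$. Push it off $\partial\tilde{M}$ except at its
endpoints, and close it up inside $\tilde{M}$. The resulting loop crosses
one component of $\partial\tilde{M}$ transversally exactly once. This is
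impossible, because $\tilde{X}$ is simply connected.

Now take a path in $W$ from $N$ to $\partial M$, and lift it so that it
starts on a component $\hat{N}$ of the preimage of $N$. By the first
paragraph the lift ends on $\hat{N}$. So the path ends on $N$, and it is
homotopic in $X$, with fixed endpoints, to a path in $N$. Both assertions
follow.
\end{proof}

\begin{thmM2}
Let $Z$ be a closed connected manifold of dimension $n\geq5$ that admits a
metric of positive scalar curvature. Let $M\subset Z$ be a compact
connected domain with smooth boundary such that
$\pi_{1}(M)\rightarrow\pi_{1}(Z)$ is injective. Assume that $\tilde{Z}$ is
spin or that $\tilde{M}$ is not spin. Then $M$ admits a metric of positive
scalar curvature with mean convex boundary.
\end{thmM2}

\begin{proof}
\emph{Step 1: enlarging $M$.} Put $\pi=\pi_{1}(M)$, and let
$X\rightarrow Z$ be the covering that corresponds to this subgroup. Then
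$M$ lifts to a domain in $X$, which we also call $M$, and
$\pi_{1}(M)\rightarrow\pi_{1}(X)$ is an isomorphism. By Theorem
\ref{thm:M3}, $M$ lies in the interior of a compact domain $\Omega$ that
has a metric of positive scalar curvature with mean convex boundary. We
keep only the component of $\Omega$ containing $M$. By Proposition
\ref{prop:lapse}, $\Omega$ has a positive symmetric double.

Put $Y=\partial\Omega$ and $W=\Omega\setminus\Int M$. Every component of
$W$ meets $\partial M$, since $\Omega$ is connected. By Lemma
\ref{lem:cover}, each component $W_{i}$ contains exactly one component
$N_{i}$ of $\partial M$, and $\pi_{1}(W_{i})$ and $\pi_{1}(N_{i})$ have
the same image in $\pi$.

\emph{Step 2: restoring the boundary.} The product $\Omega\times[0,1]$
lies over $X$ by projection. Its boundary is the union of $M\times\{1\}$
and a copy of $\Omega\cup_{Y}\bar{W}$, where $\bar{W}$ is a second copy of
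$W$. Thus $\Omega\times[0,1]$ is a cobordism over $X$ from $M$ to
$\Omega\cup_{Y}\bar{W}$, relative to $\partial M$.

Choose finitely many generators $a_{j}$ of $\pi_{1}(\bar{W}_{i})$, with
base point in $N_{i}$. By Step 1 there are loops $b_{j}$ in $N_{i}$ such
that $a_{j}b_{j}^{-1}$ is null-homotopic in $X$. Represent these classes
by disjoint circles in the interior of $\bar{W}_{i}$, and perform
surgeries on them as in (S3). We obtain a connected cobordism $W_{i}'$
from $N_{i}$ to $Y\cap W_{i}$ for which
$\pi_{1}(N_{i})\rightarrow\pi_{1}(W_{i}')$ is onto. That is,
$(W_{i}',N_{i})$ is $1$-connected. Put
\[
M_{1}=\Omega\cup_{Y}\bigsqcup_{i}W_{i}'.
\]
Since $n\geq5$, we can apply (S2) with $r=1$. It shows that $M_{1}$ is
obtained from $\Omega$ by attaching handles of index at most $n-2$. By
Lemma \ref{lem:surgery}, $M_{1}$ has a positive symmetric double.

Adding the traces of the surgeries to $\Omega\times[0,1]$, we also get a
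connected cobordism $V$ over $X$ from $M$ to $M_{1}$, relative to
$\partial M$. It has dimension $n+1\geq6$.

\emph{Step 3: restoring the interior.} The composition
\[
\pi_{1}(M)\rightarrow\pi_{1}(V)\rightarrow\pi_{1}(X)
\]
is an isomorphism, and $\pi_{1}(V)$ is finitely generated. So the kernel
of the second map is the normal closure of finitely many elements. We kill
them by surgeries in the interior of $V$, using (S3). Now $V$ still lies
over $X$, and $\pi_{1}(M)\rightarrow\pi_{1}(V)$ is an isomorphism.

The module $\pi_{2}(V,M)\cong H_{2}(\tilde{V},\tilde{M})$ is finitely
generated over $\mathbb{Z}[\pi]$, because it is the lowest homology of a
$1$-connected finite pair. The map $\pi_{2}(V)\rightarrow\pi_{2}(V,M)$ is
onto. Choose finitely many $\alpha_{j}\in\pi_{2}(V)$ whose images
generate $\pi_{2}(V,M)$.

We may assume that $w_{2}(V)$ vanishes on each $\alpha_{j}$. If
$\tilde{Z}$ is spin, this is automatic, since $TV$ is stably pulled back
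from $X$. If $\tilde{M}$ is not spin, then $w_{2}$ is nonzero on some
element of $\pi_{2}(M)$, which we add to $\alpha_{j}$ when necessary.

The classes $\alpha_{j}$ are then represented by disjoint embedded spheres
with trivial normal bundles in the interior of $V$. Since $\dim V\geq6$,
surgery on these spheres preserves $\pi_{1}(V)$ and divides $\pi_{2}(V)$
by the submodule that they generate. Afterwards $(V,M)$ is $2$-connected.

By (S2) with $m=n+1$ and $r=2$, the cobordism $V$ is built on $M_{1}$ from
handles of index at most $n-2$. Hence $M$ is obtained from $M_{1}$ by
interior surgeries of codimension at least three. Lemma \ref{lem:surgery}
shows that $M$ has a positive symmetric double, and Proposition
\ref{prop:lapse} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M1}]
We may assume that $M$ is connected and that $\partial M$ is nonempty.
Proposition \ref{prop:lapse} shows that (b) and (c) are equivalent, and
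(b) clearly implies (a).

Assume (a), and put $Z=dM=\partial(M\times[0,1])$. The projection
$q:Z\rightarrow M$ is a retraction onto one half of the double, so
$\pi_{1}(M)\rightarrow\pi_{1}(Z)$ is injective. Also $TZ$ is stably
isomorphic to $q^{*}TM$. If $\tilde{M}$ is spin, then $w_{2}(M)$ vanishes
on $\pi_{2}(M)$. Hence $w_{2}(Z)$ vanishes on $\pi_{2}(Z)$, and
$\tilde{Z}$ is spin. So Theorem \ref{thm:M2} applies and gives (c).
\end{proof}

When minimal hypersurfaces are smooth, the method of Schoen and Yau gives
more than the following corollary; see \cite{SY79,CRZ23}. Its interest is
that there is no upper bound on the dimension.

\begin{cor}
Let $Z$ be a closed connected manifold of dimension $n\geq5$ that admits a
metric of positive scalar curvature. Let $N\subset Z$ be a closed
connected two-sided hypersurface with $\pi_{1}(N)\rightarrow\pi_{1}(Z)$
injective. If $\tilde{Z}$ is spin or $\tilde{N}$ is not spin, then
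$N\times S^{1}$ admits a metric of positive scalar curvature.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:M2} and Proposition \ref{prop:lapse} to a tubular
neighborhood $N\times[0,1]$. Its double is $N\times S^{1}$.
\end{proof}

%%%% Section 5

\section{In dimension four}
\label{sec:four}

Blowing up does not destroy the Seiberg--Witten invariants of a
$4$-manifold, but it stabilizes the double. We exploit this difference,
using the following published results. For a closed oriented simply
connected $4$-manifold $X$ with $b^{+}\geq2$, let $\mathfrak{m}(X)$ be the
sum of its Seiberg--Witten invariants over the spin$^{c}$ structures whose
moduli spaces have expected dimension zero.

\begin{enumerate}
\item[(F1)] The $K3$ surface contains two disjoint nuclei \cite{GM93}. A
nucleus is a regular neighborhood of the union of a cusp fiber and a
section in an elliptic fibration of $K3$. The section is a sphere of
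square $-2$.

\item[(F2)] Two closed connected oriented $4$-manifolds with fundamental
group $\pi$, whose universal covers are not spin and which represent the
same class in $\Omega_{4}^{SO}(B\pi)$, become diffeomorphic after
connected sums with copies of $S^{2}\times S^{2}$ \cite{Kre99}.

\item[(F3)] We have $\mathfrak{m}(K3\#k\CPb)=\pm2^{k}$. This follows from
the value $\pm1$ for $K3$ and the blow-up formula \cite{Wit94,KM07}.

\item[(F4)] Suppose that a connected hypersurface admitting positive
scalar curvature cuts $X$ into two pieces, each of which contains a
homology class of positive square. Then $\mathfrak{m}(X)=0$; see
\cite[Sections 3.6, 3.11 and 36.1]{KM07}.
\end{enumerate}

In each of the two nuclei, let $S_{i}$ be the section, $C_{i}$ the cusp
fiber, and $F_{i}$ a nearby smooth fiber, where $i=0,1$. Let $A_{i}$ be a
small regular neighborhood of $F_{i}\cup S_{i}$ inside the nucleus. Its
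boundary is connected, and it contains the class $2[F_{i}]+[S_{i}]$, whose
square is $2$. Define
\[
M_{0}=K3\setminus\Int(A_{0}\cup A_{1}),\qquad M_{k}=M_{0}\#k\CPb,
\]
where the connected sums are taken in the interior.

\begin{lem}\label{lem:double4}
Each $M_{k}$ is simply connected, and for some $k$ the double $dM_{k}$
admits a metric of positive scalar curvature.
\end{lem}

\begin{proof}
Since $K3$ is simply connected, $\pi_{1}(M_{0})$ is normally generated by
the meridians of the surfaces $S_{i}$ and $F_{i}$. The cusp fiber $C_{i}$
is a topological sphere. It meets $S_{i}$ transversally in one point and
misses the other three surfaces. So the meridian of $S_{i}$ is trivial. A
generic push-off of the sphere $S_{i}$ meets $F_{i}$ once, and otherwise
meets only $S_{i}$. So the meridian of $F_{i}$ is a product of conjugates
of the meridian of $S_{i}$ and its inverse, and it is trivial too. Thus
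$M_{0}$, and hence $M_{k}$, is simply connected.

Since $M_{k}$ has two boundary components, $\pi_{1}(dM_{k})=\mathbb{Z}$.
Moreover
\[
dM_{k}=dM_{0}\#k\left(\CP\#\CPb\right).
\]
The manifolds $dM_{1}$ and $Q=(S^{1}\times S^{3})\#\CP\#\CPb$ both have
signature zero and non-spin universal cover. The group
$\Omega_{4}^{SO}(S^{1})\cong\mathbb{Z}$ is detected by the signature. By
(F2), there are $a,b\geq0$ with
\[
dM_{1}\#a(S^{2}\times S^{2})\cong Q\#b(S^{2}\times S^{2}).
\]
Because $\CP\#(S^{2}\times S^{2})\cong2\CP\#\CPb$, the left side is
diffeomorphic to $dM_{1+a}$. The right side is a connected sum of
manifolds of positive scalar curvature, so it has such a metric
\cite{GL80b,SY79}.
\end{proof}

\begin{thmM4}
There is a compact simply connected $4$-manifold $M$ with two boundary
components such that $dM$ admits a metric of positive scalar curvature,
while $M$ admits no metric of positive scalar curvature with mean convex
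boundary.
\end{thmM4}

\begin{proof}
Take $M=M_{k}$ with $k$ as in Lemma \ref{lem:double4}. Suppose that $M$
has a metric of positive scalar curvature with mean convex boundary.
Minimize area among the hypersurfaces that separate $\partial A_{0}$ from
$\partial A_{1}$. The boundary is a barrier and the dimension is four, so
we obtain a smooth closed two-sided stable minimal hypersurface $Y$ in the
interior of $M$. Each component of $Y$ admits a metric of positive scalar
curvature \cite{SY79}.

Regard $Y$ as a hypersurface in
\[
X=M\cup A_{0}\cup A_{1}=K3\#k\CPb.
\]
A generic path from $A_{0}$ to $A_{1}$ crosses $Y$ an odd number of times,
so it crosses some component $Y_{0}$ an odd number of times. Since $X$ is
simply connected, $Y_{0}$ cuts $X$ into two pieces. One contains $A_{0}$
and the other contains $A_{1}$, so each contains a class of square $2$. By
(F4) we have $\mathfrak{m}(X)=0$, which contradicts (F3).
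\end{proof}

The proof uses both boundary components. We make no claim about
$4$-manifolds with connected boundary.

\begin{thebibliography}{99}

\bibitem{Alm85} S. Almeida, Minimal hypersurfaces of a positive scalar
curvature manifold, Math. Z. 190 (1985), 73--82.

\bibitem{BH23} C. B\"{a}r and B. Hanke, Boundary conditions for scalar
curvature, in: Perspectives in Scalar Curvature, Vol. 2, World Scientific,
2023.

\bibitem{Bar93} R. Bartnik, Quasi-spherical metrics and prescribed scalar
curvature, J. Differential Geom. 37 (1993), 31--71.

\bibitem{BB83} L. B\'{e}rard-Bergery, Scalar curvature and isometry group,
in: Spectra of Riemannian Manifolds, Kaigai, Tokyo, 1983, 9--28.

\bibitem{CL24} A. Carlotto and C. Li, Constrained deformations of positive
scalar curvature metrics, J. Differential Geom. 126 (2024).

\bibitem{CRZ23} S. Cecchini, D. R\"{a}de and R. Zeidler, Nonnegative scalar
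curvature on manifolds with at least two ends, J. Topol. 16 (2023).

\bibitem{CMM24} O. Chodosh, D. M\'{a}ximo and A. Mukherjee, Complete
Riemannian 4-manifolds with uniformly positive scalar curvature, preprint,
2024.

\bibitem{Fre26} G. Frenck, The doubling conjecture for positive scalar
curvature, arXiv:2604.12901.

\bibitem{GM93} R. Gompf and T. Mrowka, Irreducible 4-manifolds need not be
complex, Ann. of Math. 138 (1993), 61--111.

\bibitem{GW79} R. Greene and H. Wu, $C^{\infty}$ approximations of convex,
subharmonic, and plurisubharmonic functions, Ann. Sci. \'{E}cole Norm. Sup.
12 (1979), 47--84.

\bibitem{Gro14} M. Gromov, Plateau--Stein manifolds, Cent. Eur. J. Math. 12
(2014), 923--951.

\bibitem{Gro23} M. Gromov, Four lectures on scalar curvature, in:
Perspectives in Scalar Curvature, Vol. 1, World Scientific, 2023.

\bibitem{GL80a} M. Gromov and H. B. Lawson, Spin and scalar curvature in
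the presence of a fundamental group. I, Ann. of Math. 111 (1980), 209--230.

\bibitem{GL80b} M. Gromov and H. B. Lawson, The classification of simply
connected manifolds of positive scalar curvature, Ann. of Math. 111 (1980),
423--434.

\bibitem{Han08} B. Hanke, Positive scalar curvature with symmetry, J. Reine
Angew. Math. 614 (2008), 73--115.

\bibitem{HKW03} B. Hanke, D. Kotschick and J. Wehrheim, Dissolving
four-manifolds and positive scalar curvature, Math. Z. 245 (2003),
545--555.

\bibitem{Kre99} M. Kreck, Surgery and duality, Ann. of Math. 149 (1999),
707--754.

\bibitem{KM07} P. Kronheimer and T. Mrowka, Monopoles and Three-Manifolds,
Cambridge University Press, 2007.

\bibitem{LM84} H. B. Lawson and M.-L. Michelsohn, Embedding and surrounding
with positive mean curvature, Invent. Math. 77 (1984), 399--419.

\bibitem{Lin14} C.-Y. Lin, Parabolic constructions of asymptotically flat
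3-metrics of prescribed scalar curvature, Calc. Var. Partial Differential
Equations 49 (2014), 1309--1335.

\bibitem{Mag12} F. Maggi, Sets of Finite Perimeter and Geometric
Variational Problems, Cambridge University Press, 2012.

\bibitem{RW23} J. Rosenberg and S. Weinberger, Positive scalar curvature on
manifolds with boundary and their doubles, Pure Appl. Math. Q. 19 (2023).

\bibitem{SY79} R. Schoen and S.-T. Yau, On the structure of manifolds with
positive scalar curvature, Manuscripta Math. 28 (1979), 159--183.

\bibitem{ST02} Y. Shi and L.-F. Tam, Positive mass theorem and the boundary
behaviors of compact manifolds with nonnegative scalar curvature,
J. Differential Geom. 62 (2002), 79--125.

\bibitem{SW04} B. Smith and G. Weinstein, Quasiconvex foliations and
asymptotically flat metrics of non-negative scalar curvature, Comm. Anal.
Geom. 12 (2004), 511--551.

\bibitem{Wal71} C. T. C. Wall, Geometrical connectivity. I, J. London Math.
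Soc. (2) 3 (1971), 597--604.

\bibitem{Wal99} C. T. C. Wall, Surgery on Compact Manifolds, 2nd ed.,
American Mathematical Society, 1999.

\bibitem{Wit94} E. Witten, Monopoles and four-manifolds, Math. Res. Lett. 1
(1994), 769--796.

\bibitem{Wu87} H. Wu, Manifolds of partially positive curvature, Indiana
Univ. Math. J. 36 (1987), 525--548.

\end{thebibliography}

\end{document}
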